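\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{proof}[1][Proof]{\medskip\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\htwo}{H^{2|2}}
\newcommand{\sk}[1]{\left\langle{#1}\right\rangle}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}

\begin{document}

\begin{center}
{\LARGE The supersymmetric hyperbolic sigma model on diamond hierarchical lattices: critical fixed point and Wegner's scaling law}\\[4mm]
{\small Claude. Autonomous unpublished manuscript}
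\end{center}

\begin{abstract}
We analyze the localization transition of the $\htwo$-model on diamond hierarchical lattices of dimension $d>2$. On every such lattice, a single critical point separates exponential localization from Ohm's law, the critical conductance is of order one on all scales, and the renormalization map has a non-trivial fixed point. The localization length $\xi$ and the conductivity $\sigma$ satisfy power-law bounds and Wegner's relation $\sigma(\beta_c+\delta)\asymp\xi(\beta_c-\delta)^{2-d}$. When the scale factor of the lattice is large, the fixed point is unique and attracts the critical trajectories. The critical exponents then exist, and they are the same for the vertex-reinforced jump process and the edge-reinforced random walk.
\end{abstract}

\section{Introduction}

\subsection{History of the $\htwo$-model and the scaling theory}

Zirnbauer \cite{Zir91} proposed the $\htwo$-model as a simplified description of the Anderson transition. On $\mathbb Z^d$, $d\ge3$, it has a delocalized phase by work of Disertori, Spencer, and Zirnbauer \cite{DSZ10}, and a localized phase by work of Disertori and Spencer \cite{DS10}. Sabot and Tarr\`es \cite{ST15} identified its horospherical field with the random environment of the vertex-reinforced jump process and, for independent Gamma distributed weights, of the edge-reinforced random walk. Poudevigne \cite{Pou24} proved monotonicity in the weights.

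The expected behavior at the transition is given by the scaling theory of Wegner \cite{Weg76} and of Abrahams, Anderson, Licciardello, and Ramakrishnan \cite{AALR79}. In dimension $d>2$, the two phases should be separated by a renormalization fixed point with one unstable direction. The critical conductance should not depend on the size of the sample. The localization length should diverge with a universal exponent $\nu$, and the conductivity should vanish with the exponent $(d-2)\nu$.

The geometries on which the $\htwo$-model has been treated recursively do not show this behavior. On regular trees, Poudevigne and Wildemann \cite{PW23} found a transition of infinite order. For Dyson's hierarchical interactions, Disertori, Merkl, and Rolles \cite{DMR21} constructed an exact block spin reduction; see \cite{DMR23,WZ25,HWZ25} for later developments. That reduction acts linearly on the weights, so it has no isolated critical fixed point. The lack of a rigorous renormalization group analysis for the $\htwo$-model is pointed out in \cite{DMR21}.

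Drunk, Fuchs, and Zirnbauer \cite{DFZ92} studied the model non-rigorously in the Migdal--Kadanoff approximation. As Berker and Ostlund \cite{BO79} observed, this approximation is exact on diamond hierarchical lattices. We prove the predictions of the scaling theory on these lattices, with uniqueness and universality restricted to large scale factors. To our knowledge, neither an unstable critical fixed point nor Wegner's relation has been established before for the $\htwo$-model on any graph.

Several of our ingredients have precursors. Integrating out vertices produces random effective weights; see \cite{STZ17} and, for edges in series, \cite{DMR24}. The composition of quantum resistors by steps in the hyperbolic plane is familiar from \cite{ATAF80}, and Shapiro \cite{Sha82} combined it with a Migdal--Kadanoff step. Our count of fixed points follows the three solutions argument of Amann \cite{Ama76}. The comparison of the two sides of the transition is in the spirit of Kesten's scaling relations \cite{Kes87}.

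\subsection{The $\htwo$-model on graphs with two terminals}

\paragraph{Overview of the paper.}
The results are stated in Section \ref{sec:results}. In Section \ref{sec:map}, we show that renormalization amounts to taking the smallest displacement among several random walks in the hyperbolic plane, and that its linearization is a positive operator. Section \ref{sec:transition} treats all diamond lattices with $d>2$ and uses no small parameter. Uniqueness of the fixed point is proved in Section \ref{sec:unique}.

\paragraph{Introduction of the model.}
A spin $v=(v^1,\ldots,v^5)$ has three even and two odd components in a Grassmann algebra. We set
\[
\sk{v,w}=v^1w^1+v^2w^2-v^3w^3+v^4w^5-v^5w^4 .
\]
The supermanifold $\htwo$ is given by $\sk{v,v}=-1$ and $v^3>0$, where inequalities refer to the body. It carries the superintegration form $\cD v=(2\pi)^{-1}dv^1dv^2\,\partial_{v^4}\partial_{v^5}\,(v^3)^{-1}$. We write $o=(0,0,1,0,0)$, and $u(v)=\log(v^1+v^3)$ for the horospherical coordinate.

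Take a finite connected graph with weights $W_e>0$ and two distinguished vertices, called terminals. Fixing the spins at the terminals to be $v$ and $v'$ gives the partition function
\begin{align}\label{eq:Z}
Z(v,v')=\int\prod_{i\text{ not a terminal}}\cD v_i\;\exp\Big(\sum_{e=\{i,j\}}W_e(1+\sk{v_i,v_j})\Big).
\end{align}
We need only the following two facts about superintegrals. The first is the one-spin case of the reduction lemma in \cite[Section 3.1]{DMR21}. The second is read off from the horospherical density in \cite{DSZ10}.

\begin{fact}\label{fact}
\begin{enumerate}
\item[(a)] If $\sk{a,a}<0$ and $a^3>0$, then $\int\cD v\,e^{\sk{v,a}}=e^{-\sqrt{-\sk{a,a}}}$.
\item[(b)] On a path whose first spin is fixed to $o$, the increments of $u$ are independent. Along an edge of weight $x$, the increment has the probability density $\sqrt{x/2\pi}\,e^{-x(\cosh u-1)-u/2}$.
\end{enumerate}
\end{fact}

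\section{$\htwo$-model on diamond lattices and results}\label{sec:results}

\subsection{Definition and phase transition}

Fix integers $b>s\ge2$. The graph $D_0$ is a single edge joining the terminals. The graph $D_{n+1}$ consists of $b$ parallel chains, each made of $s$ copies of $D_n$ in series. The terminals of $D_n$ are at distance $L_n=s^n$, and there are $(bs)^n=L_n^d$ edges, where
\[
d=1+\frac{\log b}{\log s}>2 .
\]
The usual Migdal--Kadanoff lattice for $\mathbb Z^d$ has $s=2$ and $b=2^{d-1}$.

\paragraph{Weights.}
We take independent weights with the law $\mu_\beta$ defined by
\begin{align}\label{eq:weights}
\E e^{-tW_e}=e^{-\beta V(t)},\qquad \beta>0 .
\end{align}
Here $V$ is a Bernstein function with $V(0)=0$, $V'(0)<\infty$, and $\liminf_{t\to\infty}V(t)/\log t>0$. The choice $V(t)=t$ is the $\htwo$-model with constant weights $\beta$, which describes the vertex-reinforced jump process. The choice $V(t)=\log(1+t)$ describes the edge-reinforced random walk with initial weights $\beta$.

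\paragraph{Observables.}
Let $Z_n$ be the partition function of $D_n$. By Lemma \ref{le:map} below, there is a random variable $X_n>0$ with
\begin{align}\label{eq:conductance}
Z_n(v,v')=\E\big[e^{X_n(1+\sk{v,v'})}\,\big|\,W\big].
\end{align}
Thus $D_n$ acts like a single edge of random weight $X_n$, which we call its \emph{conductance}. We also consider the correlation between the terminals,
\[
G_n=\E\int\cD v\,Z_n(o,v)\,e^{u(v)/2}.
\]
We write $f\asymp g$ if $f/g$ is bounded above and below by positive constants.

\begin{theorem}[Phase transition and Wegner's law]\label{thm:transition}
For all $b>s\ge2$ and all $V$ as above, there is $\beta_c\in(0,\infty)$ with the following properties.
\begin{enumerate}
\item[(a)] For $\beta<\beta_c$, there is $\xi(\beta)\in(0,\infty)$ with $b^{-1}e^{-L_n/\xi(\beta)}\le G_n\le e^{-L_n/\xi(\beta)}$ for all $n$.
\item[(b)] For $\beta>\beta_c$, there is $\sigma(\beta)\in(0,\infty)$ with $\E|L_n^{2-d}X_n-\sigma(\beta)|\to0$.
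\item[(c)] For $\beta=\beta_c$, one has $\limsup_n\E[X_n+X_n^{-1}]<\infty$ and $\liminf_n\operatorname{Var}X_n>0$.
\item[(d)] There are $c,C>0$ such that, for all sufficiently small $\delta>0$,
\[
\sigma(\beta_c+\delta)\asymp\xi(\beta_c-\delta)^{2-d}\qquad\text{and}\qquad c\,\delta^{-1}\le\xi(\beta_c-\delta)\le\delta^{-C}.
\]
\end{enumerate}
\end{theorem}

In particular, the conductivity vanishes continuously at $\beta_c$, and the essential singularity found on trees does not occur for any finite $d$.

\subsection{The fixed point}

For $x,y>0$, let $S(x,y)$ be an inverse Gaussian random variable with
\begin{align}\label{eq:Psi}
\E e^{-tS(x,y)}=e^{-\Psi(x,y,t)},\qquad \Psi(x,y,t)=\sqrt{(x+y)^2+2txy}-x-y .
\end{align}
We put $S(x,y)=0$ if $xy=0$. Let $\cP$ be the set of laws on $[0,\infty)$ with finite mean, endowed with the weak topology. Given $\mu\in\cP$, let $S_1\sim\mu$ and $S_{j+1}=S(X,S_j)$, where $X\sim\mu$ is independent of $S_j$. The \emph{renormalization map} $\cR:\cP\to\cP$ is defined by
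\[
\cR\mu=\text{the law of the sum of $b$ independent copies of $S_s$}.
\]
It is continuous, and the conductance $X_n$ has the law $\cR^n\mu_\beta$. For general $\mu$, we also write $X_n$ for a variable with law $\cR^n\mu$. We call $\mu$ \emph{insulating} if $X_n\to0$ in probability, \emph{metallic} if $X_n\to\infty$ in probability, and \emph{critical} otherwise. The Laplace transform of $\mu$ is denoted by $\varphi_\mu$.

\begin{theorem}[Existence of a fixed point]\label{thm:existence}
For all $b>s\ge2$, the map $\cR$ has a fixed point $\mu_*\in\cP$ with $\int x^{-1}\mu_*(dx)<\infty$.
\end{theorem}

\begin{theorem}[Uniqueness and universality]\label{thm:unique}
For every compact interval $I\subset(2,\infty)$ there is $s_0$ such that the following holds whenever $s\ge s_0$ and $d\in I$.
\begin{enumerate}
\item[(a)] The only fixed points of $\cR$ in $\cP$ are $\delta_0$ and $\mu_*$.
\item[(b)] If $\mu\in\cP$ is critical and has a finite moment of some negative order, then $\|\varphi_{\cR^n\mu}-\varphi_{\mu_*}\|_\infty\to0$ exponentially fast.
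\item[(c)] There is $\nu=\nu(b,s)\in[1,\infty)$ such that, for every $V$, as $\delta\downarrow0$,
\[
\xi(\beta_c-\delta)\asymp\delta^{-\nu},\qquad\sigma(\beta_c+\delta)\asymp\delta^{(d-2)\nu}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
We do not prove Theorem \ref{thm:unique} for small $s$. For $s=2$, we obtain Theorems \ref{thm:transition} and \ref{thm:existence} only. The exponent $\nu$ depends on the lattice, and no claim is made about the exponents of $\mathbb Z^d$.
\end{remark}

\section{Derivation of the renormalization map}\label{sec:map}

\subsection{Edges in series and in parallel}

Given $\mu\in\cP$, we abbreviate $S=S_s$, $Y=S_{s-1}$, and $\psi(t)=\E e^{-tS}$, so that $\varphi_{\cR\mu}=\psi^b$. Let
\[
\ell(x)=\sqrt{\frac{x}{2\pi}}\int_{\mathbb R}e^{-x(\cosh u-1)}du=\int_0^\infty\sqrt{\frac{2x}{2x+a}}\;\frac{e^{-a}\,da}{\sqrt{\pi a}} .
\]
The function $\ell$ is concave, increases from $0$ to $1$, and satisfies $\ell(x)\le e^{-c/(1+x)}$. For $X\sim\mu$ we put
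\[
m=\E X,\qquad\rho=\E X^{-1}=\int_0^\infty\varphi_\mu(t)\,dt,\qquad M=\E\ell(X).
\]
The symbols $m_n,\rho_n,M_n,\varphi_n,\psi_n$ refer to $\cR^n\mu$.

\begin{lemma}[Reduction to one edge]\label{le:map}
Formula \eqref{eq:conductance} holds with $X_n\sim\cR^n\mu_\beta$, and $G_n=M_n$. Moreover, $\E\ell(S(x,y))=\ell(x)\ell(y)$.
\end{lemma}

\begin{proof}
Put $t=-1-\sk{v,v'}$. Fact \ref{fact}(a) with $a=xv+yv'$ gives
\[
\int\cD v''\,e^{x(1+\sk{v,v''})+y(1+\sk{v'',v'})}=e^{-\Psi(x,y,t)}=\E e^{S(x,y)(1+\sk{v,v'})}.
\]
Hence two edges in series may be replaced by one edge of weight $S(x,y)$. Weights of parallel edges add. Formula \eqref{eq:conductance} follows by induction. Given $W$, all weights that arise have finite moments of every positive and negative order, which justifies interchanging expectations and superintegrals. By Fact \ref{fact}(b), the expectation of $e^{u/2}$ is $\ell(x)$ across one edge and $\ell(x)\ell(y)$ across two edges in series. This gives the other claims.
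\end{proof}

The standard formulas for the inverse Gaussian law read
\begin{align}
\E S(x,y)&=\frac{xy}{x+y},&\operatorname{Var}S(x,y)&=\frac{(xy)^2}{(x+y)^3},\label{eq:IG1}\\
1+\E S(x,y)^{-1}&=(1+x^{-1})(1+y^{-1}),&\E e^{2S(x,y)}&=e^{2\min(x,y)}.\label{eq:IG2}
\end{align}
If $x_1,\ldots,x_j$ are the weights in the chain, iteration and Jensen's inequality give
\begin{align}\label{eq:chain}
\E[S_j\mid x_1,\ldots,x_j]\le\Big(\sum_ix_i^{-1}\Big)^{-1}\le\frac1{j^2}\sum_ix_i,\qquad\E S_j^{-1}=(1+\rho)^j-1 .
\end{align}

\subsection{Random walks in the hyperbolic plane}

Write $1+t=\cosh r$, $1+t'=\cosh r'$, and $\omega=y\sinh r\sinh r'$. Using modified Bessel functions, define
\[
j_y(t,t')=y\,e^{-y(t+t'+tt')}I_0(\omega),\qquad k_y(t,t')=y\,\frac{\sinh r}{\sinh r'}\,e^{-y(t+t'+tt')}I_1(\omega).
\]
Since $1\le2I_1(\omega)/\omega\le e^\omega$ and $\omega\le y(t+t'+tt')$, we have
\begin{align}\label{eq:kbounds}
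\tfrac12y^2t(t+2)\,e^{-y(t+t'+tt')}\le k_y(t,t')\le\tfrac12y^2t(t+2).
\end{align}
A \emph{$\mu$-step} is a step in the hyperbolic plane with a uniform direction and a length $r$ distributed according to $\PP(\cosh r-1>t)=\varphi_\mu(t)$. An atom of $\mu$ at $0$ corresponds to $r=\infty$. We write $\mu\preceq\mu'$ if $\varphi_\mu\ge\varphi_{\mu'}$. This order implies that the means are ordered in the same way.

\begin{lemma}[Series law]\label{le:series}
\begin{enumerate}
\item[(a)] One has $e^{-\Psi(x,y,t)}=e^{-yt}+\int_0^\infty k_y(t,t')e^{-xt'}dt'$. Consequently, composition in series and the map $\cR$ preserve $\preceq$.
\item[(b)] If $r$ is the displacement after $j$ independent $\mu$-steps, then $\E e^{-tS_j}=\PP(\cosh r-1>t)$. Composition in series is associative in law.
\item[(c)] One has $\partial_tk_y=-\partial_{t'}j_y$ and $\int_0^\infty|\partial_tk_y(t,t')|\,dt'\le2y$.
\end{enumerate}
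\end{lemma}

\begin{proof}
For $p>a\ge0$ and $q=\sqrt{p^2-a^2}$, we use the classical Laplace transforms
\[
\int_1^\infty e^{-pz}I_0\big(a\sqrt{z^2-1}\big)dz=\frac{e^{-q}}q,\qquad\int_1^\infty e^{-pz}\frac{aI_1(a\sqrt{z^2-1})}{\sqrt{z^2-1}}dz=e^{-q}-e^{-p}.
\]
Take $p=x+y\cosh r$ and $a=y\sinh r$, so that $q=\Psi+x+y$. The second transform gives the formula in (a). Monotonicity follows from $k_y\ge0$ and the symmetry of $\Psi$ in $x,y$. The first transform gives
\begin{align}\label{eq:j}
-\partial_te^{-\Psi(x,y,t)}=\int_0^\infty j_y(t,t')\,xe^{-xt'}dt'.
\end{align}
Let $\Delta$ be the distance between two points with radii $r,r'$ and angle $\alpha$ between them. By the hyperbolic law of cosines, $j_y(t,t')$ is the average of $ye^{-y(\cosh\Delta-1)}$ over $\alpha$. The area element is $dt\,d\alpha$. Hence \eqref{eq:j} is the density of $\cosh r-1$ after a $\delta_x$-step followed by a $\delta_y$-step. Averaging over $x,y$ and iterating proves (b).

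Comparing \eqref{eq:j} with the derivative of (a) yields the identity in (c). For fixed $r$ and $\alpha$, the distance $\Delta$ is convex in $r'$. Therefore $ye^{-y(\cosh\Delta-1)}$ has total variation at most $2y$ in $r'$, and so does $j_y$.
\end{proof}

Put $\gamma_n(r)=-\log\big(s^2\varphi_n(\cosh r-1)\big)$. A displacement larger than $sr$ requires a step longer than $r$. Hence (b) and a union bound give
\begin{align}\label{eq:tail}
\gamma_{n+1}(sr)\ge b\,\gamma_n(r).
\end{align}

\subsection{Linearization}

Let $\cB$ be the space of absolutely continuous functions on $[0,\infty)$ that vanish at infinity and have finite norm $\|f\|=\int_0^\infty|f'|\,dt$. Note that $\|f\|_\infty\le\|f\|$. We identify $-f'$ with a radial integrable function on the hyperbolic plane. Both the convolution of such functions and the pointwise product in $\cB$ are bounded bilinear operations. By Lemma \ref{le:series}(b), the map $\varphi_\mu\mapsto\varphi_{\cR\mu}$, for laws without an atom at $0$, thus extends to a polynomial map on $\cB$. Its derivative is Lipschitz continuous on bounded sets.

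By Lemma \ref{le:series}(c), the derivative at $\varphi_\mu$ acts on $\{f\in\cB:f(0)=0\}$ as
\begin{align}\label{eq:A}
A_\mu f=sb\,\psi^{b-1}K_\mu f,\qquad K_\mu f(t)=\E\int_0^\infty k_Y(t,t')f(t')\,dt'.
\end{align}
Operator norms always refer to this subspace of $\cB$. Formula \eqref{eq:A} also defines a positive operator on all bounded measurable functions, and Lemma \ref{le:series} gives
\begin{align}\label{eq:K}
K_\mu1(t)=1-\E e^{-tY}\le\min(1,mt),\qquad|(K_\mu f)'|\le2m\|f\|_\infty .
\end{align}
Multiplying all weights by a constant corresponds to the direction $w_\mu(t)=-t\varphi_\mu'(t)=\E[tXe^{-tX}]$. The next lemma is the source of the instability.

\begin{lemma}[Scaling of the weights]\label{le:scaling}
Let $\mu\in\cP$ have no atom at $0$, and write $\Psi=\Psi(X,Y,t)$ with $X\sim\mu$ independent of $Y$. Then
\[
w_{\cR\mu}+b\,\psi^{b-1}\,\E\big[(\Psi-t\partial_t\Psi)e^{-\Psi}\big]\le A_\mu w_\mu\le s\,w_{\cR\mu}.
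\]
Here $\Psi-t\partial_t\Psi>0$ for $t>0$.
\end{lemma}

\begin{proof}
The last claim holds because $\Psi$ is strictly concave in $t$ and vanishes at $t=0$. For $c\ge1$, formula \eqref{eq:Psi} gives
\[
\Psi(cx,y,t)\le\Psi(x,y,ct)\le c\,\Psi(x,y,t)=\Psi(cx,cy,t).
\]
Let $S_j^{(c)}$ be the variable $S_j$ built from weights multiplied by $c$. By induction and monotonicity, the laws satisfy $cS_j\preceq S_j^{(c)}\preceq c^jS_j$. Using the upper bound for $j=s$ and the lower bound for $j=s-1$, we get
\[
\psi(c^st)\le\E e^{-tS^{(c)}_s}\le\E e^{-c\Psi(X,Y,t)}.
\]
Equality holds at $c=1$. Take $b$-th powers and differentiate there.
\end{proof}

\section{The phase transition}\label{sec:transition}

In this section, constants may depend on $b$ and $s$.

\subsection{The two phases}

We compare with laws that have an atom at $0$. For such a law, put $p_n=\PP(X_n>0)$ and $\tilde\rho_n=\E[X_n^{-1}\mid X_n>0]$. A chain conducts if and only if all its edges do. If $k\ge1$ chains conduct, the inverse of their total conductance is at most $k^{-2}$ times the sum of their inverse conductances. With \eqref{eq:chain}, this yields
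\begin{align}\label{eq:diluted}
p_{n+1}=\pi(p_n):=1-(1-p_n^s)^b,\qquad\tilde\rho_{n+1}\le\frac sb\,\tilde\rho_n\,e^{s\tilde\rho_n}\big(1+b^2s(1-p_n)\big).
\end{align}

\begin{lemma}[Finite size criteria]\label{le:criteria}
There are $p_*\in(0,1)$ with $\theta:=(b/s)p_*^{s-1}<1$ and $a_*,c>0$ such that the following holds for all $\mu\in\cP\setminus\{\delta_0\}$.
\begin{enumerate}
\item[(a)] There is $\xi\in(0,\infty]$ with $b^{-1}e^{-s^n/\xi}\le M_n\le e^{-s^n/\xi}$ for all $n$. If $M_n\le1/(2b)$ for some $n$, then $\xi\le s^n/\log2$, and $\mu$ is insulating.
\item[(b)] If $\PP(X\ge a_*)\ge p_*$, then $m_n\ge c(b/s)^n$, and $X_n\to\infty$ in probability, uniformly in $\mu$.
\item[(c)] For all $a\ge0$, one has $m_1\le ba+(b/s)\,\PP(X>a)^{s-1}m$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The function $\ell$ is increasing and subadditive, so Lemma \ref{le:map} gives
\begin{align}\label{eq:M}
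M_n^s\le M_{n+1}\le bM_n^s .
\end{align}
Hence $-s^{-n}\log M_n$ decreases to a limit $1/\xi$ and exceeds it by at most $s^{-n}\log b$.

(b) We first show that $\pi(p)>p$ whenever $p<1$ and $bp^{s-1}\ge s$. If $p\le1-s^{-3/2}$, then
\[
-p^{-1}\log(1-p)\le\tfrac32(1-2^{-3/2})^{-1}\log s<s,
\]
and so $1-\pi(p)\le e^{-sp}<1-p$. If $p>1-s^{-3/2}$, then $b\ge3$ gives $1-\pi(p)\le s^3(1-p)^3<1-p$. By continuity, there is $p_*$ with $\theta<1$ and $\pi(p)>p$ on $[p_*,1)$.

By monotonicity, it suffices to treat $\mu=p_*\delta_{a_*}+(1-p_*)\delta_0$. Then $p_n\uparrow1$, and $\sum_n(1-p_n)<\infty$ by the cubic bound above. For large $a_*$, induction in \eqref{eq:diluted} gives $\tilde\rho_n\le Ca_*^{-1}(s/b)^n$. Both claims follow, using $m_n\ge p_n/\tilde\rho_n$.

(c) Let $p=\PP(X>a)$. If some weight in a chain is at most $a$, the conditional mean in \eqref{eq:chain} is at most $a$. The complementary event contributes at most $p^s\,\E[X\mid X>a]/s\le p^{s-1}m/s$ to $\E S$.
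\end{proof}

Define the exit time
\[
N(\mu)=\inf\{n\ge0:\ M_n\le1/(2b)\ \text{ or }\ \PP(X_n\ge a_*)\ge p_*\}.
\]
By the lemma, $\mu$ is critical if and only if $N(\mu)=\infty$. An insulating or metallic law eventually satisfies its criterion with strict inequalities. Hence the sets of insulating and of metallic laws are open.

\subsection{Compactness and existence of a fixed point}

\begin{lemma}[Bounds before the exit time]\label{le:compact}
For all $C',a>0$ there are $C,n_0$ with the following property. If $m\le C'$ and $\varphi_\mu(t)\le C't^{-a}$ for all $t$, then for $n_0\le n\le N(\mu)$ the law $\cR^n\mu$ belongs to
\[
\cK=\{\mu'\in\cP:\ m(\mu')\le C,\ \varphi_{\mu'}(t)\le Ct^{-2}\text{ for all }t>0\}.
\]
Every fixed point in $\cP\setminus\{\delta_0\}$ also belongs to such a set.
\end{lemma}

\begin{proof}
For $n<N$, Lemma \ref{le:criteria}(c) gives $m_{n+1}\le\theta m_n+ba_*$. Thus $m_n\le C$ for $n\le N$. For $n<N$ we also have $\ell(m_n)\ge M_n>1/(2b)$, and hence $m_n\ge c_1>0$.

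Choose $a_0>0$ and $k$ with $\theta^kC+ba_0/(1-\theta)<c_1$. If $i+k<N$, then Lemma \ref{le:criteria}(c) shows that $\PP(X_l>a_0)>p_*$ for some $l\in[i,i+k)$. Therefore, if $J\ge1$ and $J+k\le n\le N$, there is $j\in(J,J+k]$ with
\[
\cR^n\mu\succeq\cR^j\big(p_*\delta_{a_0}+(1-p_*)\delta_0\big).
\]
The atom at $0$ of the law on the right vanishes as $j\to\infty$. Fixing $J$ large, we find $r_0$ with $\gamma_n(r_0)\ge1$ for these $n$. By assumption, $\gamma_0(r)\ge cr$ for large $r$. After increasing $r_0$, this holds for $r\ge r_0$, and \eqref{eq:tail} gives $\gamma_n(r_0)\ge1$ for $n<J+k$ as well.

For $r\ge r_0$ and $n\le N$, put $j=\min(n,\lfloor\log_s(r/r_0)\rfloor)$. Then
\[
\gamma_n(r)\ge b^j\gamma_{n-j}(rs^{-j})\ge c\,(b/s)^jr .
\]
The right-hand side exceeds $2r$ once $j$ exceeds a constant $n_0$. This proves the bound on $\varphi_n$. For a fixed point other than $\delta_0$, one has $N=\infty$ and may take $n$ arbitrarily large. Then the assumption on $\gamma_0$ is not used.
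\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
The set $\cC=\{\mu\in\cP:m\le(b+1)a_*/(1-\theta)\}$ is compact, convex, and metrizable. Continuous self-maps of $\cC$ thus have a fixed point index; see \cite{GD03}. The index is additive and homotopy invariant. It equals $1$ on the whole of $\cC$, and it equals $1$ for a constant map on an open set containing its value.

The closed set $\cF=\{\mu\in\cC:\mu([a_*,\infty))\ge p_*\}$ lies in the open set of metallic laws. Choose continuous functions $\chi_1,\chi_2:\cC\to[0,1]$ such that $\chi_2=1$ near $\cF$, $\chi_1=1$ where $\chi_2>0$, and $\chi_1=0$ on non-metallic laws. Let $\tilde\cR\mu$ be the law of
\[
(1-\chi_2(\mu))X_1+\chi_1(\mu)a_*,\qquad X_1\sim\cR\mu .
\]
By Lemma \ref{le:criteria}(c), $\tilde\cR$ is a continuous self-map of $\cC$.

Let $\mu$ be a fixed point of $\tilde\cR$. If $\chi_1(\mu)=1$, then $\mu\in\cF$, and so $\mu=\delta_{a_*}$. If $0<\chi_1(\mu)<1$, then $\chi_2(\mu)=0$ and $\cR\mu\preceq\mu$. This gives $\cR^n\mu\preceq\mu$ for all $n$, which is impossible for a metallic law. Hence every fixed point of $\tilde\cR$ other than $\delta_{a_*}$ is fixed by $\cR$.

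The map $\tilde\cR$ is constant near $\delta_{a_*}$, so this point has index $1$. On the closure of $U=\{\mu\in\cC:M<1/(2b)\}$ we have $\tilde\cR=\cR$. By \eqref{eq:M}, the homotopy $\mu\mapsto a\cR\mu+(1-a)\delta_0$, $0\le a\le1$, has no fixed point on $\partial U$. Thus $U$ has index $1$ as well. Since the total index is $1$, there is a fixed point $\mu_*$ outside $U\cup\{\delta_{a_*}\}$. Lemma \ref{le:compact} gives $\rho(\mu_*)<\infty$.
\end{proof}

\subsection{Growth of perturbations}

Fix a set $\cK$ as in Lemma \ref{le:compact}. For $\mu\in\cK$, the variables $X,Y,S$ and their inverses have bounded means by \eqref{eq:chain}, so they are tight in $(0,\infty)$. In particular, $\psi(t)\le C/t$, $w_\mu(t)\asymp t$ on bounded intervals, and $w_\mu(t)\to0$ uniformly as $t\to\infty$. From \eqref{eq:A} and \eqref{eq:K}, we obtain
\begin{align}\label{eq:upper}
|A_\mu f(t)|\le C\min(t,t^{-1})\|f\|_\infty,\qquad\|(A_\mu f)'\|_\infty+\|A_\mu f\|\le C\|f\|_\infty .
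\end{align}
The lower bound in \eqref{eq:kbounds} gives, for $f\ge0$ and every $T$,
\begin{align}\label{eq:lower}
A_\mu f(t)\ge c_T\,t\int_0^Tf(t')\,dt'\qquad\text{for }0\le t\le T .
\end{align}

\begin{lemma}[Uniform expansion]\label{le:growth}
Let $\mu,\cR\mu,\ldots,\cR^n\mu\in\cK$. Write $A_k,w_k$ for the objects associated with $\cR^k\mu$, and put $P_{k,n}=A_{n-1}\cdots A_k$. Let $h_0\in\cB$ satisfy $h_0(0)=0$, $h_0\ge c_0w_0$, and $\|h_0\|\le1/c_0$. Put $h_k=P_{0,k}h_0$ and $\Lambda_k=\|h_k\|_\infty$. Then, for $0\le k\le n$,
\[
c\,\vartheta^{n-k}\le\frac{\Lambda_n}{\Lambda_k}\le Cs^{n-k},\qquad\|P_{k,n}\|\le C\frac{\Lambda_n}{\Lambda_k},\qquad h_n(1)\ge c\Lambda_n .
\]
The constants $c,C>0$ and $\vartheta>1$ depend only on $b$, $s$, $\cK$, and $c_0$.
\end{lemma}

\begin{proof}
Put $a_k=\|P_{k,n}w_k\|_\infty$. Then $a_n\asymp1$, and Lemma \ref{le:scaling} gives $a_{k+1}\le a_k\le sa_{k+1}$.

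\emph{Step 1: Upper bound.} By \eqref{eq:upper}, we have $A_k1\le Cw_{k+1}+\frac12$. Hence $\|P_{k,n}1\|_\infty\le Ca_{k+1}+\frac12\|P_{k+1,n}1\|_\infty$, and backward induction gives
\begin{align}\label{eq:P1}
\|P_{k,n}1\|_\infty\le C_1a_k .
\end{align}

\emph{Step 2: Lower bound.} Put $\eta=1/(2C_1)$, and take $T\ge2$ so large that all $w_k$ are at most $\eta$ on $[T,\infty)$. For $f\ge0$ and $k<n$, inequality \eqref{eq:lower} and then \eqref{eq:P1} give
\begin{align}\label{eq:minor}
A_kf\ge c\,(w_{k+1}-\eta)_+\int_0^Tf,\qquad\|P_{k,n}f\|_\infty\ge\frac c2\,a_{k+1}\int_0^Tf .
\end{align}

\emph{Step 3: Exponential growth.} By Lemma \ref{le:scaling} and tightness, $f=A_kw_k-w_{k+1}$ is non-negative and bounded below by a positive constant on $[1,2]$. Thus \eqref{eq:minor} yields
\[
A_{k+1}A_kw_k\ge w_{k+2}+c'(w_{k+2}-\eta).
\]
Applying $P_{k+2,n}$ and \eqref{eq:P1}, we get $a_k\ge(1+c'/2)a_{k+2}$. Hence $c\vartheta^{n-k}\le a_k\le s^{n-k}$.

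\emph{Step 4: Comparison with $\Lambda_n/\Lambda_k$.} By \eqref{eq:P1}, $\Lambda_n\le C_1a_k\Lambda_k$. For the converse, let $k<n$, and choose $j\le k$ with $\Lambda_j$ maximal. If $j\ge1$, then \eqref{eq:upper} shows that $h_j$ is $C\Lambda_j$-Lipschitz and bounded by $C\Lambda_j/t$. Provided $T$ was chosen large enough, it follows that
\begin{align}\label{eq:mass}
\int_0^Th_j\ge c\Lambda_j .
\end{align}
For $j=0$, this holds by assumption. Now \eqref{eq:minor} gives $\Lambda_n\ge ca_{j+1}\Lambda_j\ge c'a_k\Lambda_k$. Hence $\Lambda_n/\Lambda_k\asymp a_k$, which proves the first claim.

Applied to initial pieces of the trajectory, the first claim gives $\Lambda_j\asymp\Lambda_{j-1}$ for all $j$. The second claim follows from \eqref{eq:P1} for $P_{k,n-1}$ and \eqref{eq:upper} for $A_{n-1}$. Moreover, the proof of \eqref{eq:mass} now applies to every $j$, with a larger $T$. Together with \eqref{eq:lower}, this gives the last claim.
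\end{proof}

\subsection{Wegner's law}

We now show that the exit time is the same on both sides of the critical point, up to a bounded error.

\begin{proof}[Proof of Theorem \ref{thm:transition}]
The laws $\mu_\beta$ increase with $\beta$ in the order $\preceq$. By Lemma \ref{le:criteria}, they are insulating for small $\beta$ and metallic for large $\beta$. Both properties are open, so the critical values form a non-empty compact interval $[\beta_-,\beta_+]$.

The curve $\beta\mapsto e^{-\beta V}$ is smooth in $\cB$. Put $h_n^\beta=-\partial_\beta\varphi_n^\beta$, so that $h^\beta_{n+1}=A_n^\beta h_n^\beta$. Concavity gives $V\ge tV'$, that is, $h^\beta_0\ge w_0/\beta$. By Lemma \ref{le:scaling}, $h_n^\beta\ge w_n/\beta$ for all $n$.

Lemma \ref{le:compact} applies uniformly in a neighborhood of $[\beta_-,\beta_+]$. The exit conditions are closed, so we may assume $N>n_0$ in this neighborhood. From now on we count time from $n_0$, which changes $\xi$ and $\sigma$ only by constant factors. Then Lemma \ref{le:growth} applies with uniform constants as long as the trajectory stays in $\cK$, and in particular up to time $N$.

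\emph{Claims (a)--(c).} For every $n$,
\[
1\ge\varphi_n^{\beta_-}(1)-\varphi_n^{\beta_+}(1)=\int_{\beta_-}^{\beta_+}h_n^\beta(1)\,d\beta\ge c\vartheta^n(\beta_+-\beta_-).
\]
Hence $\beta_-=\beta_+=:\beta_c$. Claim (a) follows from Lemma \ref{le:criteria}(a). Claim (c) follows from Lemma \ref{le:compact} and the variance formula in \eqref{eq:IG1}.

Let $\beta>\beta_c$. By \eqref{eq:chain}, $(s/b)^nm_n$ decreases to a limit $\sigma$, which is positive by Lemma \ref{le:criteria}(b). Replacing $x_1$ and $x_2$ by their harmonic mean shows that
\[
s^2\Big(\sum_{i=1}^sx_i^{-1}\Big)^{-1}\le\sum_{i=1}^sx_i-\frac{(x_1-x_2)^2}{x_1+x_2}.
\]
For an independent copy $X_n'$ of $X_n$, we obtain
\[
\E\frac{(X_n-X_n')^2}{X_n+X_n'}\le sm_n-\frac{s^2}bm_{n+1}=o(m_n).
\]
By the Cauchy--Schwarz inequality, $\E|X_n-m_n|\le\E|X_n-X_n'|=o(m_n)$. This proves (b).

\emph{Claim (d).} Let $\beta=\beta_c\pm\delta$ and $N=N(\mu_\beta)$. Lemma \ref{le:criteria}, together with $M_{N-1}>1/(2b)$ and $m_N\le C$, gives
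\begin{align}\label{eq:xisigma}
\xi(\beta)\asymp s^N\quad\text{if }\beta<\beta_c,\qquad\sigma(\beta)\asymp(s/b)^N\quad\text{if }\beta>\beta_c .
\end{align}
Symbols without a superscript now refer to $\beta_c$. For a small constant $\varepsilon>0$, let $n(\delta)$ be the largest $n$ such that $\delta\Lambda_k\le\varepsilon$ for all $k\le n$. Then $\delta\Lambda_{n(\delta)}\asymp\varepsilon$. We claim that for $n\le n(\delta)$ and $|\beta'-\beta_c|\le\delta$,
\begin{align}\label{eq:distortion}
\|h_n^{\beta'}-h_n\|\le C\varepsilon\Lambda_n,\qquad\|\varphi_n^{\beta'}-\varphi_n\|\le C\delta\Lambda_n,
\end{align}
with $C$ independent of $\varepsilon$.

Assume inductively that $\|h_k^{\beta'}-h_k\|\le\Lambda_k$ for all $k<n$ and all such $\beta'$. Then $\|h_k^{\beta'}\|\le C\Lambda_k$. Integration over $\beta'$ gives $\|\varphi_k^{\beta'}-\varphi_k\|\le C\delta\Lambda_k$, and hence $\|A_k^{\beta'}-A_k\|\le C\delta\Lambda_k$. We write
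\begin{align}\label{eq:duhamel}
h_n^{\beta'}-h_n=P_{0,n}(h_0^{\beta'}-h_0)+\sum_{k<n}P_{k+1,n}(A_k^{\beta'}-A_k)h_k^{\beta'}.
\end{align}
By Lemma \ref{le:growth}, the norm of the right-hand side is at most
\[
C\delta\Lambda_n\Big(1+\sum_{k<n}\Lambda_k\Big)\le C\delta\Lambda_n^2\le C\varepsilon\Lambda_n.
\]
For small $\varepsilon$, this closes the induction and proves \eqref{eq:distortion}.

There is $\eta>0$ with $\varphi_n(1)\in[2\eta,1-2\eta]$ for all $n$. By Lemma \ref{le:criteria}, there is a constant $k_0$ with $\varphi^\beta_{N+k_0}(1)\notin[\eta,1-\eta]$. For small $\varepsilon$, the second bound in \eqref{eq:distortion} thus forces $N+k_0>n(\delta)$.

Conversely, suppose $N\ge n(\delta)$. The set $\cK$ contains every law that lies between two of its elements in the order $\preceq$. Hence, for all $\beta'$ between $\beta_c$ and $\beta$, the trajectory stays in $\cK$ up to time $N$. By the first bound in \eqref{eq:distortion}, $\Lambda^{\beta'}_{n(\delta)}\ge\Lambda_{n(\delta)}/2$. Lemma \ref{le:growth} gives
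\[
1\ge\Big|\int_{\beta_c}^\beta h_N^{\beta'}(1)\,d\beta'\Big|\ge c\,\vartheta^{N-n(\delta)}\,\delta\Lambda_{n(\delta)}\ge c\,\varepsilon\,\vartheta^{N-n(\delta)}.
\]
Thus $|N-n(\delta)|\le C$ for both signs. By \eqref{eq:xisigma},
\begin{align}\label{eq:wegner}
\xi(\beta_c-\delta)\asymp s^{n(\delta)},\qquad\sigma(\beta_c+\delta)\asymp s^{(2-d)n(\delta)},\qquad\Lambda_{n(\delta)}\asymp\delta^{-1}.
\end{align}
Since $c\vartheta^n\le\Lambda_n\le Cs^n$, claim (d) follows.
\end{proof}

\section{Uniqueness of the fixed point}\label{sec:unique}

Choose $D$ such that $d\in I$ implies $s^{1+1/D}\le b\le s^D$. In this section $s$ is large, and the constants $c,C$ depend only on $D$ unless stated otherwise. We abbreviate
\[
\Omega=\frac s{\log s},\qquad Q=s^{1/20},\qquad\kappa=\kappa(\mu)=Q\,(1+m/s).
\]

\subsection{Concentration along critical trajectories}

\begin{lemma}[Upper tail of a long chain]\label{le:chaintail}
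For every $B>0$ and all $s\ge s_1(B)$, the following holds for $\mu\in\cP$, $s-2\le j\le s$, and $p\in\{1,2,3\}$:
\begin{align}\label{eq:chaintail}
\E[S_j^p;\,S_j>\kappa]\le s^{-B}\kappa^p .
\end{align}
If $\E S\ge2s^{-B}\kappa$, then moreover $\E[S_j;\,S_j\le\kappa]\ge\frac12\E S_j$, $\E S_j^p\le2\kappa^{p-1}\E S_j$, and
\begin{align}\label{eq:psibound}
\psi(t)\le\exp\big(-\tfrac14\E S\,\min(t,\kappa^{-1})\big).
\end{align}
\end{lemma}

\begin{proof}
Cut the chain into $k$ pieces of length at least $s/(2k)$. Their conductances $Y_1,\ldots,Y_k$ are independent, with means at most $2km/s$. By associativity and \eqref{eq:IG2}, we have $\E[e^{2S_j}\mid Y_1,\ldots,Y_k]\le e^{2\min_iY_i}$. Markov's inequality gives
\[
\PP(S_j>x)\le\PP\big(\min_iY_i>x/2\big)+e^{-x}\le\Big(\frac{4km}{sx}\Big)^k+e^{-x}.
\]
For $k\ge4$, the left-hand side of \eqref{eq:chaintail} is thus at most $C_k\kappa^p(Q^{-k}+e^{-Q})$. It suffices to take $k>20B+4$. The remaining claims follow from $\E S_j\ge\E S$ and from $1-e^{-x}\ge x/2$ on $[0,1]$.
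\end{proof}

\begin{lemma}[Size of the critical conductance]\label{le:regular}
There is $C_0=C_0(D)$ with the following property. Let $\mu\in\cP$ be either a critical law with a finite moment of some negative order, or a fixed point other than $\delta_0$. Then $m_n\le C_0\Omega$ and $\rho_n\le C_0/\Omega$ for all large $n$.
\end{lemma}

\begin{proof}
\emph{The mean.} For all $n$, we have $1/(2b)<M_{n+1}\le b\,\ell(m_n)^s\le b\,e^{-cs/(1+m_n)}$. Hence $m_n\ge c\Omega$. In particular, there is an $n$ with $m_{n+1}\ge m_n/\sqrt s$.

For any such $n$, one has $\kappa(\cR^n\mu)\le s^{-2/5}m_{n+1}$ and $\E S=m_{n+1}/b$. Thus \eqref{eq:psibound} applies with $B=D$. With $\epsilon=\exp(-s^{2/5}/4)$, it gives
\begin{align}\label{eq:dominate}
\cR^{n+1}\mu\succeq(1-\epsilon)\,\delta_{m_{n+1}/4}+\epsilon\,\delta_0 .
\end{align}
Suppose that $e^{4s/m_{n+1}}\le b/(4s)$. Starting \eqref{eq:diluted} from the law on the right, both $1-p_k$ and $\tilde\rho_k$ would be at least halved in every step. Then $\mu$ would be metallic. We conclude that $m_{n+1}\le8D\Omega$. It follows that $m_{n+2}\ge c\Omega\ge m_{n+1}/\sqrt s$, so the argument can be repeated. Hence there is $n_1$ such that, for all $n\ge n_1$,
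\begin{align}\label{eq:dominate2}
m_n\le8D\Omega,\qquad\cR^n\mu\succeq(1-\epsilon)\,\delta_{c\Omega}+\epsilon\,\delta_0 .
\end{align}

\emph{The inverse mean.} By \eqref{eq:dominate2} and \eqref{eq:chain}, we have $\psi_n(t)\le s\epsilon+s^C/t$ for $n\ge n_1$. For a suitable $r_1=C'\log s$, this gives $\gamma_n(r_1)\ge b/2$ for all $n>n_1$. We split $\rho_n=\int\varphi_n\,dt$ into three ranges, where $1+t=\cosh r$.

For $r<r_1$, we use $\varphi_n(t)\le e^{-c\Omega t}+\epsilon$. This range contributes at most $C/\Omega$.

For $r_1\le r<r_1s^{n-n_1}$, put $j=\lfloor\log_s(r/r_1)\rfloor$. By \eqref{eq:tail},
\[
\gamma_n(r)\ge\tfrac12b^{j+1}\ge\frac{b\,r}{2sr_1}\ge3r .
\]
This range contributes at most $s^{-2}$.

On the remaining range, Lemma \ref{le:compact} bounds $\varphi_n(t)$ by a multiple of $t^{-2}$ that does not depend on $n$. Its contribution tends to $0$ as $n\to\infty$.
\end{proof}

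\subsection{One unstable direction}

We call a law \emph{regular} if $m\le C_0\Omega$ and $\rho\le C_0/\Omega$. The regular laws form a convex set, and they satisfy $m\ge\Omega/C_0$. Put
\[
[f]=\int_0^\infty f(t)\,dt,\qquad\|f\|_\Omega=\int_0^\infty(1+\Omega t)|f(t)|\,dt .
\]

\begin{lemma}[The linearization has almost rank one]\label{le:rankone}
For regular $\mu$,
\begin{align}\label{eq:Ymoments}
c\,\E S\le\E Y^2\le CQ\,\E S,\qquad\E Y^3\le CQ^2\,\E S .
\end{align}
Assume in addition that $\Omega/(2C_0)\le b\,\E S\le2C_0\Omega$. Then
\begin{align}\label{eq:psimoments}
\int_0^\infty t^p\psi(t)^{b-1}dt\asymp\Omega^{-p-1}\qquad\text{for }1\le p\le4,
\end{align}
and there is a function $g_\mu$ such that, for all $f$ with $\|f\|_\Omega<\infty$,
\begin{align}\label{eq:rankone}
[g_\mu]\ge3,\qquad\|g_\mu\|_\Omega\le s^{1/10},\qquad\|A_\mu f-[f]\,g_\mu\|_\Omega\le s^{-3/4}\|f\|_\Omega .
\end{align}
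\end{lemma}

\begin{proof}
By \eqref{eq:chain}, we have $\E S^{-1}\le s^{C_0}$, and hence $\E S\ge s^{-C_0}$. Since $\kappa\le2Q$, Lemma \ref{le:chaintail} applies with $B=C_0+1$. Moreover, $\PP(X<\kappa)\le\kappa\rho\le\frac12$. For $p\in\{1,2\}$, this yields
\begin{align}\label{eq:addedge}
\E S_{j+1}^p\ge\E\Big(\frac{XS_j}{X+S_j}\Big)^p\ge2^{-p-1}\,\E[S_j^p;\,S_j\le\kappa].
\end{align}
Thus $\E Y\le8\,\E S$, and the upper bounds in \eqref{eq:Ymoments} follow from Lemma \ref{le:chaintail}.

For the lower bound, let $j$ be the even one of $s-2$ and $s-1$. The two halves of the chain $S_j$ have independent, identically distributed conductances $x,y$. Put $q_i=\E[\sqrt x;\,2^i\le x<2^{i+1}]$ for $i\in\mathbb Z$. By \eqref{eq:IG1},
\[
\E S_j\le C\sum_{i,i'}2^{-|i-i'|/2}q_iq_{i'}\le C\sum_iq_i^2\le C\,\E\frac{(xy)^2}{(x+y)^3}\le C\,\E S_j^2 .
\]
If $j=s-1$, this is the required bound. If $j=s-2$, combine it with \eqref{eq:addedge} and \eqref{eq:chaintail}, noting that $s^{-B}\kappa^2=o(\E S)$.

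Under the additional assumption, Jensen's inequality, \eqref{eq:psibound}, and $\psi(t)\le s^{C_0}/t$ give
\[
e^{-C\Omega t}\le\psi(t)^{b-1}\le\min\big\{e^{-c\Omega\min(t,1/Q)},\ (s^{C_0}/t)^{b-1}\big\}.
\]
Splitting the integral at $1/Q$ and $2s^{C_0}$ proves \eqref{eq:psimoments}.

Define $g_\mu(t)=\frac12sb\,\E Y^2\,t(t+2)\psi(t)^{b-1}$. Then $[g_\mu]\ge c\log s$ and $\|g_\mu\|_\Omega\le CQ\log s$. By \eqref{eq:kbounds},
\begin{align*}
|A_\mu f(t)-[f]\,g_\mu(t)|&\le\tfrac12sb\,\E Y^3\,t(t+2)\psi(t)^{b-1}\int_0^\infty(t+t'+tt')|f(t')|\,dt'\\
&\le Cs\Omega Q^2\,t(t+2)(t+\Omega^{-1})\psi(t)^{b-1}\|f\|_\Omega .
\end{align*}
By \eqref{eq:psimoments}, the $\|\cdot\|_\Omega$-norm of the right-hand side is at most $CsQ^2\Omega^{-2}\|f\|_\Omega$. This proves \eqref{eq:rankone} for large $s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
\emph{Claims (a) and (b).} Let $\mu$ be as in Lemma \ref{le:regular}, and put $f_n=\varphi_n-\varphi_{\mu_*}$. We consider only large $n$. Then $\mu_*$ and $\cR^n\mu$ are regular, and \eqref{eq:psimoments}, applied at time $n-1$, gives $\int t|f_n|\,dt\le C\Omega^{-2}$.

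The laws $\mu^{(a)}=(1-a)\mu_*+a\cR^n\mu$, $0\le a\le1$, are regular, and
\begin{align}\label{eq:secant}
f_{n+1}=\int_0^1A_{\mu^{(a)}}f_n\,da .
\end{align}
We check that they satisfy the additional assumption of Lemma \ref{le:rankone}. Let $e(a)$ be the value of $\E S$ for $\mu^{(a)}$. We have
\[
\frac{xy}{x+y}=y-y^2\int_0^\infty e^{-(x+y)t}dt,
\]
and the law of $S$ is symmetric and multilinear in the laws of its $s$ edges. Therefore, by \eqref{eq:Ymoments},
\[
e'(a)=-s\,\E\Big[Y^2\int_0^\infty e^{-Yt}f_n(t)\,dt\Big]=-s\,[f_n]\,\E Y^2+O(sQ^2\Omega^{-2})\,e(a).
\]
The sign of the first term does not depend on $a$. Hence $\log e$ is monotone up to an error that vanishes as $s\to\infty$. Both $be(0)$ and $be(1)$ are means of regular laws. It follows that $\Omega/(2C_0)\le be(a)\le2C_0\Omega$ for all $a$.

Put $x_n=|[f_n]|$ and $y_n=\|f_n\|_\Omega$. Both sequences are bounded. By \eqref{eq:rankone} and \eqref{eq:secant},
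\[
x_{n+1}\ge3x_n-s^{-3/4}y_n,\qquad y_{n+1}\le s^{1/10}x_n+s^{-3/4}y_n .
\]
If $x_n>s^{-1/2}y_n$, then $x_{n+1}\ge2x_n$ and $x_{n+1}>s^{-1/2}y_{n+1}$. By induction, $x_n$ would be unbounded. Therefore $x_n\le s^{-1/2}y_n$, and so $y_{n+1}\le y_n/2$, for all large $n$.

From here on, constants may depend on $b$, $s$, and the initial law. The functions $f_n$ are uniformly Lipschitz, so $\|f_n\|_\infty\le C\sqrt{y_n}$. This proves (b). Taking $\mu$ to be a fixed point proves (a). Since the sets $\cK$ are convex, \eqref{eq:upper} and \eqref{eq:secant} show that $\|f_n\|$ decays exponentially as well.

\emph{Claim (c).} Put $A_*=A_{\mu_*}$. Apply Lemma \ref{le:growth} to the constant trajectory $\mu_*$ with $h_0=w_{\mu_*}$. It gives
\[
\|A_*^j\|\,\|A_*^k\|\le C\|A_*^{j+k}\|,\qquad c\vartheta^n\le\|A_*^n\|\le Cs^n .
\]
The norms are also submultiplicative. By Fekete's lemma, $\|A_*^n\|\asymp\lambda^n$, where $\lambda\in(1,s]$ is the spectral radius of $A_*$.

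Now take any $V$, and use the notation from the proof of Theorem \ref{thm:transition}. The law $\mu_{\beta_c}$ has a finite moment of some negative order. By the above, the numbers $\epsilon_k=\|A_k-A_*\|$ are summable. Expanding as in \eqref{eq:duhamel}, once around each of the two trajectories, we obtain
\begin{align*}
\lambda^{-n}\|P_{0,n}\|&\le C+C\sum_{k<n}\epsilon_k\,\lambda^{-k}\|P_{0,k}\|,\\
\Lambda_n^{-1}\|A_*^n\|&\le C+C\sum_{k<n}\epsilon_k\,\Lambda_k^{-1}\|A_*^k\| .
\end{align*}
By Gronwall's inequality, both left-hand sides are bounded. Hence $\Lambda_n\asymp\lambda^n$. Inserting this into \eqref{eq:wegner} proves (c) with $\nu=\log s/\log\lambda$, which does not depend on $V$.
\end{proof}

\end{document}
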